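\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\gon}{\operatorname{gon}}

\begin{document}

\title[Stability of regular automorphisms and uniform boundedness]{Stability of regular automorphisms of $\C^k$ and uniform boundedness for families of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

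\begin{abstract}
We develop a stability theory for holomorphic families of regular polynomial automorphisms of $\C^k$, in every dimension and with no condition on the Jacobian. The sum of the positive Lyapunov exponents of the equilibrium measure is continuous. Its pluriharmonicity is locally equivalent to the existence of an equilibrium web, and to the holomorphic motion of the saddle cycles linked to that measure. As an application, the gonality of the dynatomic curves tends to infinity in every non-constant one-parameter family of H\'enon maps defined over a number field. Hence these families satisfy the uniform boundedness of periodic points over function fields.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The two-dimensional theory}

Dujardin and Lyubich \cite{DL15} adapted the stability theory of rational maps \cite{Lyu83,MSS83} to polynomial automorphisms of $\C^2$. They considered \emph{substantial} families, i.e., families which are dissipative or have no persistent relation between multipliers. For these, the periodic points keep their type exactly when the closure of the saddles moves under a branched holomorphic motion. Berger and Dujardin \cite{BD17} then showed that this motion is unbranched almost everywhere for every hyperbolic measure. The positive Lyapunov exponent of the equilibrium measure is plurisubharmonic and continuous in the parameter \cite{Duj07}. Dujardin asked whether its harmonicity characterizes stability \cite[Question~2.5]{Duj21}, as it does for rational maps \cite{DeM03}. Substantiality is conjectured to be superfluous in \cite[\S2.2]{CD26}.

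These works depend on the dimension. In the plane, stable and unstable manifolds are curves, so the $\lambda$-lemma can be applied inside them. Moreover, the exponent is given by the formula of Bedford and Smillie \cite{BS98}, an integral over the critical points of the Green function on these curves.

\subsection{Higher dimensions and dynatomic curves}

The higher-dimensional analogues of H\'enon maps are the regular automorphisms of Sibony \cite{Sib99}. Their ergodic theory is well developed \cite{dT10,DS14,DS16}, and the sum of their positive exponents is plurisubharmonic in families \cite{Pha05}. To our knowledge, for $k\geq3$ neither the continuity of this sum nor any stability theorem was available.

For endomorphisms of $\P^k$, Berteloot, Bianchi and Dupont \cite{BBD18} replaced the $\lambda$-lemma by \emph{equilibrium webs}, which are invariant measures on spaces of holomorphic graphs. Recently, Bianchi, Ji and Xie \cite{BJX26} proved that a web always forces the repelling cycles of the Julia set to persist. Their key observation is that two graphs of a compact invariant family cannot meet at a point where the derivatives of the iterates are unbounded on every non-zero vector. This observation is our starting point.

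We also address an arithmetic problem. The H\'enon version of the Morton--Silverman conjecture predicts a uniform bound for the number of rational periodic points; see \cite{Ing14}. Along a one-parameter family, its function field analogue amounts to the growth of the gonality of the dynatomic curves. Doyle and Poonen \cite{DP20} proved this growth for $z^d+t$. Ji and Xie \cite{JX26} proved it for all non-isotrivial families on $\P^1$, and for generic sequences of curves in bifurcating families of endomorphisms of $\P^N$. H\'enon maps are not covered by these results. In addition, families of Jacobian $1$, which are natural in arithmetic, are not substantial.

\subsection{Main results}

Let $L(\lambda)$ be the sum of the positive Lyapunov exponents of the equilibrium measure $\mu_\lambda$ of $f_\lambda$. The terms used below are defined in Section~\ref{s:defs}. The \emph{linked} cycles are, roughly, the saddles homoclinically related to $\mu_\lambda$. They account for asymptotically all periodic points.

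\begin{thm}\label{t:main}
Let $(f_\lambda)_{\lambda\in M}$ be a holomorphic family of regular automorphisms of $\C^k$, $k\geq2$, over a connected complex manifold. Consider the conditions:
\begin{enumerate}
\item[\textup{(A)}] The linked cycles move holomorphically over $M$.
\item[\textup{(A')}] A positive proportion of the periodic points move holomorphically over $M$.
\item[\textup{(B)}] The function $L$ is pluriharmonic.
\item[\textup{(C)}] There is an equilibrium web over $M$.
\end{enumerate}
Then:
\begin{enumerate}
\item[\textup{(i)}] The function $L$ is continuous and plurisubharmonic.
\item[\textup{(ii)}] Conditions \textup{(A)}, \textup{(A')} and \textup{(C)} are equivalent, and they imply \textup{(B)}.
\item[\textup{(iii)}] If $M$ is simply connected, the four conditions are equivalent.
\item[\textup{(iv)}] The web is unique when it exists, and it induces measurable conjugacies between the systems $(f_\lambda,\mu_\lambda)$.
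\end{enumerate}
\end{thm}

Accordingly, we call the support of $dd^cL$ the \emph{bifurcation locus}.

Let now $S$ be a smooth irreducible affine curve and $(f_t)_{t\in S}$ an algebraic family of regular automorphisms of $\C^2$. A \emph{dynatomic curve} is an irreducible component $\Gamma$ of $\{(t,z):f_t^n(z)=z\}$, for some $n\geq1$. We write $\deg\Gamma$ for its degree over $S$. Its genus and gonality are those of its smooth projective model.

\begin{thm}\label{t:gon}
Assume that $S$ and $f$ are defined over a number field, and that the bifurcation locus is not empty. Then every sequence of distinct dynatomic curves satisfies
\[
\gon(\Gamma_n)\longrightarrow\infty
\qquad\text{and}\qquad
\operatorname{genus}(\Gamma_n)/\deg\Gamma_n\longrightarrow\infty .
\]
The bifurcation locus is not empty for every non-constant family of H\'enon maps $(x,y)\mapsto(P_t(x)+a_ty,x)$ with $P_t$ monic and centered. The same is true for non-constant families of compositions of such maps in which each factor has constant Jacobian.
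\end{thm}

\begin{cor}\label{c:ubc}
Let $f$ be as in Theorem~\ref{t:gon} and let $D\geq1$. There is an integer $N$ with the following properties.
\begin{enumerate}
\item If $F$ is the function field of a complex curve of gonality at most $D$ and $t\in S(F)$ is non-constant, then $f_t$ has at most $N$ periodic points in $F^2$.
\item For each $n>N$, there are only finitely many algebraic points $(t,z)$ of degree at most $D$ such that $z$ has exact period $n$ under $f_t$.
\end{enumerate}
\end{cor}

This applies to $(x,y)\mapsto(x^2+t+ay,x)$ for every non-zero algebraic number $a$.

\subsection{Outline of the proofs}

In Section~\ref{s:unique} we apply the criterion of \cite{BJX26} in both directions of time. It shows that a web transports the homoclinic relation between a cycle and the equilibrium measure. An entropy count then prevents the unstable manifold of the cycle from having too small a dimension, and likewise for the stable one. So the cycle remains a saddle. In Section~\ref{s:cycles} we recover $L$ from the multipliers of the linked cycles.

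The passage from (B) to a web, in Section~\ref{s:disc}, is the main analytic step. There is no critical set, so we use the discriminant of the equations defining the intersection of a horizontal plane with the $N$-th preimage of a vertical one. We prove that its normalized logarithm is $NL+O(1)$ on average. The bounded error comes from a large deviation estimate, in a way reminiscent of the avalanche principle \cite{GS01}. When $L$ is harmonic, this bound forces many intersection points to move holomorphically, and they converge to a web.

For Theorem~\ref{t:gon} we follow the strategy of \cite{JX26}: curves of small gonality produce webs. We conclude with the rigidity theorem of Cantat and Dujardin \cite{CD26}.

\section{Regular automorphisms, webs and linked cycles}\label{s:defs}

Let $f$ be a polynomial automorphism of $\C^k$, and let $d_\pm\geq2$ be the degrees of $f^{\pm1}$. Let $I^\pm\subset\P^{k-1}$ be the zero sets of their homogeneous parts of top degree. The map $f$ is \emph{regular} if $I^+\cap I^-=\varnothing$. We use the following facts \cite{Sib99,dT10,DS14,DS16}.

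There is an integer $1\leq p\leq k-1$ such that $\dim I^+=k-p-1$, $\dim I^-=p-1$ and
\[
d:=d_+^p=d_-^{k-p}.
\]
The limits $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are locally uniform, and $K:=\{G^+=G^-=0\}$ is the compact set of bounded orbits. The \emph{equilibrium measure}
\[
\mu:=(dd^cG^+)^p\wedge(dd^cG^-)^{k-p}
\]
is a mixing probability measure on $K$. Its entropy is $\log d$, which is the topological entropy of $f|_K$. It has $p$ positive and $k-p$ negative Lyapunov exponents. We set $J:=\supp\mu$. The map $f^n$ has $d^n$ fixed points counted with multiplicity, and they equidistribute towards $\mu$.

In a \emph{holomorphic family} $(f_\lambda)_{\lambda\in M}$, all the maps are regular and $d_\pm$ are constant. Then $G^\pm$ are continuous on $M\times\C^k$, the measure $\mu_\lambda$ varies continuously, and $K_\lambda$ is locally uniformly bounded. By Montel's theorem, the set
\[
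\K:=\{\gamma\in\mathcal O(M,\C^k):\gamma(\lambda)\in K_\lambda\text{ for all }\lambda\}
\]
is compact. Put $e_\lambda(\gamma):=\gamma(\lambda)$ and $(\F\gamma)(\lambda):=f_\lambda(\gamma(\lambda))$, so that $\F$ is a homeomorphism of $\K$. As in \cite{BBD18}, an \emph{equilibrium web} is an $\F$-invariant probability measure $\nu$ on $\K$ with $(e_\lambda)_*\nu=\mu_\lambda$ for all $\lambda$.

\begin{lem}\label{l:web}
Let $\nu\neq0$ be a positive measure on $\mathcal O(M,\C^k)$ with $(e_\lambda)_*\nu\leq\mu_\lambda$ for a dense set of parameters. Then there is an equilibrium web over $M$.
\end{lem}

\begin{proof}
By the continuity of $G^\pm$, the measure $\nu$ is carried by $\K$. Let $\tau$ be its mass and $\nu'$ a limit value of $\frac1n\sum_{j<n}\F^j_*\nu$. For $\lambda$ in the dense set, $(e_\lambda)_*\nu'$ is invariant and dominated by the ergodic measure $\mu_\lambda$, so it equals $\tau\mu_\lambda$. By continuity this holds for all $\lambda$.
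\end{proof}

For a periodic point $q$ of $f$, set
\[
W^u(q):=\Big\{w:\limsup_{j\to\infty}\tfrac1j\log\|f^{-j}w-f^{-j}q\|<0\Big\}.
\]
By the strong unstable manifold theorem, this is an immersed complex manifold. Its dimension is the number of multipliers of modulus larger than $1$. We define $W^s(q)$ symmetrically. We say that $w$ \emph{follows $z$ in the future} if
\[
\bar d_n(z,w):=\frac1n\sum_{j=0}^{n-1}\|f^jz-f^jw\|\longrightarrow0,
\]
and \emph{in the past} if the same holds for $f^{-1}$. The point $q$ is \emph{linked} if every $z$ in some set of positive $\mu$-measure is followed in the future by a point of $W^u(q)\cap J$, and in the past by a point of $W^s(q)\cap J$. A linked point belongs to $J$. When $k=2$, every saddle is linked, by \cite[\S9]{BLS93a} and \cite[Lemma~5.1]{DL15}; we shall not need this fact.

\begin{lem}\label{l:linked}
A linked point has $p$ multipliers of modulus larger than $1$ and $k-p$ multipliers of modulus less than $1$.
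\end{lem}

\begin{proof}
By symmetry it suffices to show that $u:=\dim W^u(q)\geq p$. There are embedded balls $W\Subset W'\Subset W''$ in $W^u(q)$, and a set $Z$ of positive outer measure, such that each $z\in Z$ is followed in the future by a point of $W\cap J$.

We count separated points as in \cite{Gro03}. Let $\varepsilon$ be small and let $B$ be a ball containing the $1$-neighborhood of $J$. Consider the part of $\{(w,fw,\dots,f^{n-1}w):w\in W'\}$ which lies in $B^n$. Its volume is at most
\[
C\int_{W'}\Big(\sum_{j<n}dd^c\log(1+\|f^j\|^2)\Big)^u\leq C'n^ud_+^{un},
\]
by the Chern--Levine--Nirenberg inequality. An $(n,\varepsilon)$-separated subset of $W\cap J$ gives disjoint balls of radius $\varepsilon/2$ centered on this manifold. By Lelong's inequality, it has at most $C_\varepsilon n^ud_+^{un}$ elements.

Hence, for large $n$, a subset of $Z$ of outer measure bounded from below is covered by $C_\varepsilon n^ud_+^{un}$ balls of radius $2\varepsilon$ for $\bar d_n$. On the other hand, given $\eta>0$, such a covering needs at least $e^{n(h_\mu-\eta)}$ balls if $\varepsilon$ is small and $n$ is large. This is the Hamming form of Katok's entropy formula; see the proof of \cite[Theorem~1.1]{Kat80}. Thus $p\log d_+=h_\mu\leq u\log d_+$.
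\end{proof}

Let $S_n(\lambda)$ be the set of linked fixed points of $f_\lambda^n$. Condition (A) means that, for each $n$, there is a finite set $\mathcal S_n\subset\K$ such that $e_\lambda:\mathcal S_n\to S_n(\lambda)$ is bijective for all $\lambda$. Condition (A') means that
\[
\limsup_{n\to\infty}d^{-n}\,\#\{\gamma\in\K:\F^n\gamma=\gamma\}>0 .
\]

\section{Persistence of cycles via unbounded derivatives}\label{s:unique}

The following is the two-sided form of \cite[Proposition~3.1]{BJX26}, with the same proof.

\begin{prop}\label{p:unique}
Let $\lambda_0\in M$ and $z\in K_{\lambda_0}$ satisfy
\begin{equation}\label{e:unbounded}
\sup_{n\in\mathbb Z}\|D(f_{\lambda_0}^n)_zv\|=\infty\quad\text{for all }v\neq0.
\end{equation}
Then at most one $\gamma\in\K$ satisfies $\gamma(\lambda_0)=z$.
\end{prop}

\begin{proof}
Suppose that $\gamma\neq\eta$ both do. On a suitable disk through $\lambda_0$, with coordinate $t$, we have $\gamma-\eta=t^rv+O(t^{r+1})$ with $r\geq1$ and $v\neq0$. Then
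\[
\F^n\gamma-\F^n\eta=t^rD(f_{\lambda_0}^n)_zv+O(t^{r+1})\qquad(n\in\mathbb Z).
\]
The left-hand sides are uniformly bounded on the disk. Cauchy's estimate bounds their coefficients of order $r$, which contradicts \eqref{e:unbounded}.
\end{proof}

Condition \eqref{e:unbounded} holds at saddle points, and at $\mu_{\lambda_0}$-almost every point because no exponent vanishes. Every web is therefore carried by one and the same invariant Borel set $\K_0\subset\K$, on which $e_{\lambda_0}$ is injective. This gives the next statement.

\begin{cor}\label{c:unique}
There is at most one equilibrium web $\nu$. Each $e_\lambda$ is an isomorphism from $(\F,\nu)$ to $(f_\lambda,\mu_\lambda)$. In particular $\nu$ is ergodic.
\end{cor}

\begin{prop}\label{p:persist}
Condition \textup{(C)} implies condition \textup{(A)}.
\end{prop}

\begin{proof}
Let $\nu$ be the web and $\W$ its support, so that $e_\lambda(\W)=J_\lambda$ for all $\lambda$. Fix $\lambda_0,\lambda_1\in M$ and $q_0\in S_n(\lambda_0)$. By Lemma~\ref{l:linked} and Proposition~\ref{p:unique}, a unique $q\in\W$ passes through $q_0$, and $\F^nq=q$. We claim that $q(\lambda_1)$ is linked.

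Let $z$ belong to the set of positive measure given by the definition. Let $w\in W^u(q_0)\cap J_{\lambda_0}$ follow $z$ in the future, and choose $\gamma,\eta\in\W$ passing through $z$ and $w$. We check that the two properties of $w$ pass to the parameter $\lambda_1$.

First, every limit value of $\F^{-nj}\eta$ passes through $q_0$, so $\F^{-nj}\eta\to q$. For $\lambda$ in a small neighborhood $U$ of $\lambda_0$, the point $q(\lambda)$ is a saddle with uniform constants. Hence the convergence is uniformly exponential on $U$. The upper regularization of
\[
\limsup_{j\to\infty}\frac1j\log\|\F^{-nj}\eta-q\|
\]
is plurisubharmonic or identically $-\infty$. It is non-positive on $M$ and negative on $U$, hence negative everywhere by the maximum principle. Thus $\eta(\lambda_1)\in W^u(q(\lambda_1))\cap J_{\lambda_1}$.

Second, let $A\subset\K_0$ be compact and $\varepsilon>0$. By compactness and Proposition~\ref{p:unique}, there is $\delta>0$ such that, for $\sigma\in A$ and $\sigma'\in\K$,
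\[
\|\sigma(\lambda_0)-\sigma'(\lambda_0)\|<\delta
\quad\Longrightarrow\quad
\|\sigma(\lambda_1)-\sigma'(\lambda_1)\|<\varepsilon .
\]
Take a sequence of such sets $A$ with $\nu(A)\to1$. For almost every $z$, the orbit of $\gamma$ visits each of them with frequency $\nu(A)$. The values of $\F^j\gamma$ and $\F^j\eta$ at $\lambda_0$ are $\delta$-close for a set of times of density one. It follows that $\eta(\lambda_1)$ follows $\gamma(\lambda_1)$ in the future.

The same arguments apply to $f^{-1}$. By Corollary~\ref{c:unique}, the points $\gamma(\lambda_1)$ fill a set of positive measure. This proves the claim.

Let $\mathcal S_n$ be the set of graphs so obtained. They consist of saddles by Lemma~\ref{l:linked}, so they are disjoint by Proposition~\ref{p:unique}. Thus $e_{\lambda_1}$ maps $\mathcal S_n$ injectively into $S_n(\lambda_1)$. Exchanging $\lambda_0$ and $\lambda_1$ shows that this map is onto.
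\end{proof}

\begin{rem}
In \cite{BJX26}, a whole neighborhood of a repelling point is attracted to it by an inverse branch, and the contradiction comes from pluripolarity. The unstable manifold of a saddle is already pluripolar, which is why we use entropy. The exponential rate in the definition of $W^u(q)$ also matters. It excludes that two multipliers cross the unit circle simultaneously in opposite directions, which is the phenomenon avoided in \cite{DL15} by assuming substantiality. For $k\geq3$, we make no claim about saddles which are not linked.
\end{rem}

\section{Lyapunov exponents via cycles}\label{s:cycles}

We fix one regular automorphism $f$. For $q\in S_n$, let $\Jac^u(q)$ be the product of the expanding eigenvalues of $Df^n_q$. For $k=2$, the next result is in \cite{BLS93b}.

\begin{prop}\label{p:cycles}
We have $d^{-n}\#S_n\to1$ and
\[
\frac1{nd^n}\sum_{q\in S_n}\log|\Jac^u(q)|\longrightarrow L .
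\]
\end{prop}

We use three known results.

\emph{Injective coding} (Buzzi \cite[Theorem~1.1]{Buz20}, building on Ben Ovadia \cite{BO18}). Let $\mu$ be an ergodic hyperbolic measure of a smooth diffeomorphism of a closed manifold. There are a countable Markov shift $(\Sigma,\sigma)$ and a H\"older semiconjugacy $\pi$ from $\Sigma$ to the manifold such that $\pi$ is injective on $\Sigma^\#$ and $\mu(\pi(\Sigma^\#))=1$. Here $\Sigma^\#$ consists of the sequences in which some symbol recurs infinitely often in the past, and some symbol does so in the future.

\emph{Gurevich's theorem} \cite{Gur70}. A measure of maximal entropy $h<\infty$ on an irreducible countable Markov shift has full support. The cylinder defined by a loop of length $n$ at a vertex $v$ has measure $e^{-nh}$ times that of the cylinder $[v]$.

\emph{Exponents of shadowing cycles} (Kalinin \cite[\S3]{Kal11}, applied to $\Lambda^pDf$). For $c,\varepsilon>0$ there are $\delta>0$ and a set $P$ with $\mu(P)>1-\varepsilon$ such that the following holds for large $n$. If $z,f^nz\in P$, $f^nq=q$ and
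\[
\|f^jq-f^jz\|\leq\delta e^{-c\min(j,n-j)}\qquad(0\leq j\leq n),
\]
then the logarithm of the spectral radius of $\Lambda^pDf^n_q$ is within $n\varepsilon$ of $nL$.

\begin{proof}[Proof of Proposition~\ref{p:cycles}]
The restriction of $f$ to a large ball extends to a diffeomorphism of the sphere $S^{2k}$, to which we apply the coding. Let $\hat\mu$ be the lift of $\mu$. It is isomorphic to $\mu$, hence mixing.

Recode $\Sigma$ by blocks of length $2m+1$, and keep only the vertices and edges of positive $\hat\mu$-measure. We get an irreducible shift $\Sigma_m$. For large $m$ its image under $\pi$ is close to $J$, so it consists of bounded orbits of $f$. All the invariant measures of $\Sigma_m$ are carried by $\Sigma^\#$, so they have entropy at most $\log d$. Thus $\hat\mu$ has maximal entropy on $\Sigma_m$. In particular it has full support, and $\pi(\Sigma_m)\subset J$.

If $x\in\Sigma_m$ is periodic, then $\pi(x)$ is linked. Indeed, for $y\in[x_0]$, splice the past of $x$ with the future of $y$. The image of this sequence lies in $W^u(\pi(x))\cap J$ and follows $\pi(y)$ in the future. The opposite splicing gives the other condition.

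Fix $\varepsilon>0$, and let $P,\delta$ be as above, with $c$ given by the H\"older exponent of $\pi$. Set $P_v:=[v]\cap\pi^{-1}(P)$. If $m$ is large, each loop of length $n$ at $v$ whose cylinder meets $P_v\cap\sigma^{-n}P_v$ gives a point $q\in S_n$ with
\begin{equation}\label{e:good}
\Big|\frac1n\log|\Jac^u(q)|-L\Big|\leq\varepsilon .
\end{equation}
Distinct loops give distinct points. The number of these loops is at least
\[
d^n\sum_v\hat\mu(P_v\cap\sigma^{-n}P_v)/\hat\mu[v].
\]
By mixing, Fatou's lemma and the Cauchy--Schwarz inequality, the lower limit of this sum over $v$ is at least $\sum_v\hat\mu(P_v)^2/\hat\mu[v]\geq(1-\varepsilon)^2$. Finally, $\#S_n\leq d^n$ and the numbers $\frac1n\log|\Jac^u(q)|$ are bounded. The proposition follows by letting $\varepsilon\to0$.
\end{proof}

\section{Webs via discriminants}\label{s:disc}

We work in a small neighborhood of a parameter $\lambda_0$, and we often omit $\lambda$ from the notation. All the constants are uniform on this neighborhood. We normalize $dd^c$ by $dd^c\log|t|=\delta_0$, and we write $z_j:=f^j(z)$.

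\subsection{Orbit segments}

Choose linear coordinates $z=(x,y)\in\C^p\times\C^{k-p}$ such that, at $\lambda_0$, the plane $\{y=0\}$ avoids $I^+$ and the plane $\{x=0\}$ avoids $I^-$. Take thin disjoint open cones $\mathcal C^\pm$ around $I^\pm$, so that $\|y\|\asymp\|z\|$ on $\mathcal C^+$ and $\|x\|\asymp\|z\|$ on $\mathcal C^-$. For $R$ large we have
\begin{equation}\label{e:filtration}
\|z\|\geq R,\ z\notin\mathcal C^\pm
\quad\Longrightarrow\quad
\|z\|^{d_\pm}\asymp\|f^{\pm1}z\|\geq2\|z\|
\ \text{ and }\ f^{\pm1}z\in\mathcal C^\mp .
\end{equation}
Indeed, the estimates follow from the definition of $I^\pm$. If the inclusion failed, the estimate for the inverse map at $f^{\pm1}z$ would give $\|z\|\geq4\|z\|$.

Let $B$ be the ball of radius $R$, and let $Q\geq2$ bound $\|Df^{\pm1}\|$ on $B$. Increasing $R$ if needed, we deduce from \eqref{e:filtration} that, for $\|y(z_0)\|\leq1$ and $N\geq1$:
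\begin{enumerate}
\item[(a)] either $z_N\in B$ or $z_N\in\mathcal C^-$;
\item[(b)] if $\|x(z_N)\|\leq1$, then $z_0,\dots,z_N\in B$.
\end{enumerate}
For $\|b\|\leq1$, let $H_b:=\{y=b\}\simeq\C^p$ and $P_N:=x\circ f^N|_{H_b}$. By \eqref{e:filtration}, $P_N$ extends to an endomorphism of $\P^p$ of algebraic degree $d_+^N$. So the map
\[
\Phi_N(z):=(x(z_N),y(z_0))
\]
is proper of degree $d^N$ over the product of the unit balls. We put $J_N:=\det D\Phi_N$.

Let $g$ be a smooth plurisubharmonic function on $\C^p$, equal to $\log\|x\|$ for $\|x\|\geq1/2$. Let $g'$ be a similar function on $\C^{k-p}$. Then $\alpha:=(dd^cg)^p$ and $\beta:=(dd^cg')^{k-p}$ are smooth probability measures on the unit balls. Define
\[
m_N:=d^{-N}\Phi_N^*(\alpha\otimes\beta),
\qquad
L_N:=\int\log|J_N|\,dm_N .
\]
We have $m_N=\int m_{N,b}\,d\beta(b)$, where $m_{N,b}:=(dd^cg_N)^p$ on $H_b$ and $g_N:=d_+^{-N}g\circ P_N$. The measure $f^N_*m_N$ is the analogue of $m_N$ for $f^{-1}$, with the roles of $x$ and $y$ exchanged. We refer to this as \emph{time reversal}.

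By \eqref{e:filtration}, the functions $d_+^{-n}g(x\circ f^n)$ and $d_-^{-n}g'(y\circ f^{-n})$ converge locally uniformly to $G^+$ and $G^-$. The measure $f^j_*m_N$ is the mixed Monge--Amp\`ere product of the first one, for $n=N-j$, and the second one, for $n=j$. Therefore
\begin{equation}\label{e:equi}
f^j_*m_N\longrightarrow\mu\qquad\text{as }j\to\infty\text{ and }N-j\to\infty .
\end{equation}

\begin{lem}\label{l:compare}
Let $u\not\equiv-\infty$ be plurisubharmonic on $H_b$, with $u\leq\kappa\log^+\|x\|+O(1)$. For $1\leq s\leq N$,
\[
\Big|\int u\,dm_{N,b}-\int u\,dm_{s,b}\Big|\leq C\kappa\,d_+^{-s}.
\]
\end{lem}

\begin{proof}
By (a) and \eqref{e:filtration}, we have $|g_{j+1}-g_j|\leq Cd_+^{-j}$ for $j\geq1$. So $\varphi:=g_N-g_s$ is bounded by $Cd_+^{-s}$. The forms $dd^cg_j$ extend to smooth positive forms of mass one on $\P^p$, and $\varphi$ extends smoothly. We have $m_{N,b}-m_{s,b}=dd^c\varphi\wedge T$, where $T$ is a smooth positive closed form of mass $p$. On $\P^p$, the current $dd^cu$ is a difference of two positive closed currents of mass $\kappa$. Integration by parts bounds the difference of the integrals by $2p\kappa\sup|\varphi|$.
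\end{proof}

\subsection{A large deviation estimate}

Along a segment $z_0,\dots,z_N$, consider the subspaces at $z_j$ given by
\[
E_j:=Df^j(\C^p\times0),\qquad F_j:=Df^{j-N}(0\times\C^{k-p}).
\]
Let $\omega$ be the Euclidean K\"ahler form and $\omega_j:=(f^j)^*\omega|_{H_b}$. On $B$, the form $\omega$ is dominated by a multiple of the Fubini--Study form. B\'ezout's theorem then gives
\begin{equation}\label{e:bezout}
\int_{\{z_j,z_s\in B\}}\omega_j\wedge\omega_s^{p-1}\leq Cd_+^{\,j+(p-1)s}.
\end{equation}

\begin{lem}\label{l:ldt}
There are $C,c>0$ such that, whenever $n\geq1$, $j\geq0$ and $j+2n\leq N$,
\[
m_N\{\|Df^nv\|\leq2\|v\|\text{ for some }0\neq v\in E_j\}\leq Ce^{-cn}.
\]
\end{lem}

\begin{proof}
We prove the bound for each $m_{N,b}$. For $s>j$, write
\[
\omega_j\wedge\omega_s^{p-1}=A_s^2\,\omega_0^p,\qquad\omega_s^p=V_s^2\,\omega_0^p .
\]
The ratio $A_s^2/V_s^2$ is the mean of $\rho^{-2}$ over the $p$ singular values $\rho$ of $Df^{s-j}|_{E_j}$. Both $A_s$ and $V_s$ are norms of vectors of Jacobian minors, which are polynomials of degree at most $pd_+^s$.

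Take $s=j+n$ and $c_0=2\sqrt p$, and set
\[
h:=\log\max(V_s,e\,c_0A_s)-\log\max(V_s,c_0A_s).
\]
Then $0\leq h\leq1$, and $h=1$ on the event to be estimated. Where $h>0$, the least singular value of $Df^n|_{E_j}$ is at most $e\,c_0$. Each of the two terms of $h$ satisfies the hypothesis of Lemma~\ref{l:compare} with $\kappa=pd_+^s$. Hence, for $0\leq l\leq n$ and $t:=s+l$,
\[
\int h\,dm_{N,b}\leq\int h\,dm_{t,b}+Cd_+^{-l}.
\]
On the support of $m_{t,b}$, the points $z_0,\dots,z_t$ lie in $B$ by (b), and $m_{t,b}\leq Cd^{-t}\omega_t^p$. If moreover $h>0$, the least singular value of $Df^{n+l}|_{E_j}$ is at most $e\,c_0Q^l$. So $\omega_t^p\leq CQ^{2l}\omega_j\wedge\omega_t^{p-1}$ there. By \eqref{e:bezout},
\[
\int h\,dm_{t,b}\leq CQ^{2l}d_+^{\,j-t}\leq CQ^{2l}d_+^{-n}.
\]
We conclude by taking $l=\lfloor\varepsilon n\rfloor$, where $0<\varepsilon<1$ satisfies $Q^{4\varepsilon}\leq d_+$.
\end{proof}

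\subsection{Approximation of $L$ with bounded error}

\begin{prop}\label{p:bounded}
There is a constant $C$ such that $|L_N-NL|\leq C$ whenever $N$ is a power of $2$.
\end{prop}

\begin{proof}
Let $U_j$ be the image under $Df^j$ of the unit $p$-vector of $\C^p\times0$. Let $U'_j$ be the image under $Df^{j-N}$ of the unit $(k-p)$-vector of $0\times\C^{k-p}$. The Jacobian $\delta:=\det Df$ is constant in $z$, so
\begin{equation}\label{e:factor}
|J_N|=|\delta|^{N-j}\,\|U_j\|\,\|U'_j\|\,\theta_j ,
\end{equation}
where $\theta_j\in[0,1]$ is the product of the sines of the principal angles between $E_j$ and $F_j$. We first take $N=2j$ and estimate the integral of the logarithm of each factor.

\emph{Step 1: the two norms.} The density of $m_{j,b}$ is at most $Cd^{-j}|J_j|^2$. So \eqref{e:bezout} gives
\[
\int\frac{\|U_j\|^2}{|J_j|^2}\,dm_j\leq C .
\]
Since $|J_j|\leq\|U_j\|$, Jensen's inequality yields
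\begin{equation}\label{e:norm}
\int\log\|U_j\|\,dm_j=L_j+O(1).
\end{equation}
The coordinates of $U_j$ have degree at most $pd_+^j$. By Lemma~\ref{l:compare}, we can replace $m_j$ by $m_{2j}$ in \eqref{e:norm}. The analogue of $L_j$ for $f^{-1}$ is $L_j-j\log|\delta|$. Hence, by time reversal,
\[
\int\log\big(|\delta|^j\|U'_j\|\big)\,dm_{2j}=L_j+O(1).
\]

\emph{Step 2: the angle.} Let $1\leq n\leq j/2$. We apply Lemma~\ref{l:ldt} to $E_j$ and, by time reversal, to $F_{j+n}$. Outside a set of $m_{2j}$-measure at most $Ce^{-cn}$, all unit vectors $v\in E_j$ and $v'\in F_j$ satisfy $\|Df^nv\|>2$ and $\|Df^nv'\|<1/2$. Then $\|v-v'\|\geq Q^{-n}$, and so $\theta_j\geq(2Q^n)^{-k}$. Thus there is $c'>0$ such that
\[
m_{2j}\{\theta_j<e^{-s}\}\leq Ce^{-c's}\qquad\text{for }0\leq s\leq c'j .
\]
By monotonicity, this measure is at most $Ce^{-c'^2j}$ for all larger $s$.

For very large $s$ we use a cruder bound. The measure $m_{2j}$ is carried by $B$ and has density at most $C|J_{2j}|^2$. By \eqref{e:factor}, $|J_{2j}|\leq Q^{2kj}\theta_j$ on its support. Hence
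\[
m_{2j}\{\theta_j<e^{-s}\}\leq CQ^{4kj}e^{-2s}\leq Ce^{-s}\qquad\text{for }s\geq4kj\log Q .
\]
Integrating over the three ranges of $s$, we get $\int|\log\theta_j|\,dm_{2j}\leq C$.

Steps 1 and 2 show that $|L_{2j}-2L_j|\leq C$. So $L_N/N$ has a limit $\ell$ along the powers of $2$, and $|L_N-N\ell|\leq C$.

\emph{Step 3: identification of the limit.} On $\overline B\times\operatorname{Gr}(p,\C^k)$, let $\psi(z,E)$ be the logarithm of the modulus of the Jacobian of $Df_z|_E$. Let $\tilde m_N$ be the average over $0\leq j<N$ of the images of $m_N$ under $z\mapsto(z_j,E_j)$. Take a limit value $\tilde\mu$ along the powers of $2$. It is invariant under the lift of $f$, and it projects to $\mu$ by \eqref{e:equi}. By \eqref{e:norm}, $\int\psi\,d\tilde\mu=\ell$.

By Lemma~\ref{l:ldt}, the open set of pairs $(z,E)$ such that $\|Df^nv\|<2\|v\|$ for some $v\in E$ has $\tilde\mu$-measure at most $Ce^{-cn}$. By the Borel--Cantelli lemma, almost every $E$ is transverse to the stable Oseledets space at $z$. The Jacobian of $Df^n$ on such a space grows at the rate $L$. So the Birkhoff averages of $\psi$ converge to $L$ almost everywhere, and $\ell=L$.
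\end{proof}

The \emph{discriminant}
\[
\Delta_N(\lambda,a,b):=\prod_{\Phi_{N,\lambda}(z)=(a,b)}J_{N,\lambda}(z)
\]
is holomorphic, and
\begin{equation}\label{e:disc}
L_N(\lambda)=d^{-N}\iint\log|\Delta_N(\lambda,a,b)|\,d\alpha(a)\,d\beta(b).
\end{equation}
So $L_N$ is plurisubharmonic. It is also continuous, being the integral over $B$ of a continuous function times $|J_N|^2\log|J_N|$.

\begin{cor}\label{c:local}
If $M$ is a disk and $L$ is harmonic, every parameter has a neighborhood over which there is an equilibrium web.
\end{cor}

\begin{proof}
We may assume that the parameter is $0$ and that Proposition~\ref{p:bounded} holds on $\D$. Let $N$ be a power of $2$. The functions $L_N-NL$ are subharmonic and uniformly bounded. By Jensen's formula, there is $r>0$, independent of $N$, such that $dd^cL_N$ has mass at most $1/4$ on $\D_r$. By \eqref{e:disc}, the mean number of zeros of $\Delta_N(\cdot,a,b)$ in $\D_r$ is at most $d^N/4$.

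For almost every $(a,b)$, the curve $\{(\lambda,z):\Phi_{N,\lambda}(z)=(a,b)\}$ is smooth, by Sard's theorem. It is a branched covering of $\D_r$ of degree $d^N$, and the zeros of $\Delta_N$ count its ramification points. A component of degree $e\geq2$ has at least $e-1\geq e/2$ of them, by the Riemann--Hurwitz formula. Hence, on average, at least $d^N/2$ components are graphs of maps $\gamma:\D_r\to B$.

Give the weight $d^{-N}$ to each map $\F^{N/2}\gamma$ and integrate over $(a,b)$. We obtain a measure $\nu_N$ of mass at least $1/2$ on the compact set $\mathcal O(\D_r,\overline B)$. It satisfies $(e_\lambda)_*\nu_N\leq(f_\lambda^{N/2})_*m_{N,\lambda}$. By \eqref{e:equi}, Lemma~\ref{l:web} applies to any limit value of $\nu_N$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

By Proposition~\ref{p:bounded}, $L$ is locally a uniform limit of continuous plurisubharmonic functions. This proves (i). Assertion (iv) is Corollary~\ref{c:unique}.

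We prove (ii). Proposition~\ref{p:persist} gives (C)$\Rightarrow$(A), and Proposition~\ref{p:cycles} gives (A)$\Rightarrow$(A'). Assume (A'), and give the weight $d^{-n}$ to each fixed point of $\F^n$ in $\K$. The number of these graphs through a periodic point of $f_\lambda$ is at most its multiplicity. Since periodic points equidistribute, Lemma~\ref{l:web} applies to a non-zero limit value of these measures. So (C) holds.

Assume (A). For $q\in\mathcal S_n$, the function $\lambda\mapsto\frac1n\log|\Jac^u(q(\lambda))|$ is pluriharmonic, and it is locally bounded independently of $n$ and $q$. By Proposition~\ref{p:cycles}, $L$ is a locally bounded pointwise limit of pluriharmonic functions. So (B) holds.

We prove (iii). Assume (B) and set $\mathcal Z_n:=\{(\lambda,q):q\in S_n(\lambda)\}$. By Corollary~\ref{c:local} and Proposition~\ref{p:persist}, $\mathcal Z_n$ is a finite unramified covering over every holomorphic disk in $M$. Fix $\lambda_0$. The points of $S_n(\lambda_0)$ are saddles, so they continue as disjoint graphs of periodic points over a small ball centered at $\lambda_0$. Over each radial disk of this ball, the covering $\mathcal Z_n$ must coincide with these graphs. Thus $\mathcal Z_n\to M$ is a covering. It is trivial when $M$ is simply connected, which is (A). \qed

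\section{Proof of Theorem~\ref{t:gon}}

Here $k=2$, and $S$ and $f$ are defined over a number field $\mathbb K\subset\C$. We use two facts. First, a regular automorphism of $\C^2$ has no periodic algebraic curve \cite{BS91}. Second, suppose that it is defined over a number field, and take a sequence of periodic points of which each algebraic curve contains only finitely many terms. Then their Galois orbits equidistribute towards $\mu$, by a theorem of Lee \cite{Lee13}.

Let $(\Gamma_n)$ be a sequence of distinct dynatomic curves. They are finite over $S$. Let $Y_n$ be the union of all the Galois conjugates of $\Gamma_n$ and of all their images under the iterates of $f$. This is a finite union of curves with the same degree, genus and gonality. Let $\rho_{n,t}$ be the probability measure on its fiber over $t$, counted with multiplicity.

\begin{lem}\label{l:galois}
For every $t\in S(\overline\Q)$ we have $\rho_{n,t}\to\mu_t$.
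\end{lem}

\begin{proof}
The multiplicity of a periodic point $q$ as a fixed point of the iterates of $f_t$ is bounded \cite{SS74}. So only finitely many dynatomic curves pass through $(t,q)$. It follows that the least period on the support of $\rho_{n,t}$ tends to infinity.

If $C\subset\C^2$ is an irreducible curve, then $C\cap f_t^j(C)$ is finite for all $j\neq0$. Hence the return times to $C$ on that support tend to infinity. As $\rho_{n,t}$ is $f_t$-invariant, we get $\rho_{n,t}(C)\to0$.

The measure $\rho_{n,t}$ is also an average of uniform measures on Galois orbits over $\mathbb K(t)$, all contained in $K_t$. Suppose that $\int\varphi\,d\rho_{n,t}\geq\int\varphi\,d\mu_t+2\varepsilon$ along a subsequence, for a continuous function $\varphi$. Then the orbits on which the mean of $\varphi$ exceeds $\int\varphi\,d\mu_t+\varepsilon$ have total weight bounded from below. There are countably many curves over $\overline\Q$, and each has weight tending to zero. So we can select among these orbits a sequence contradicting Lee's theorem.
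\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gon}]
Suppose that one of the two limits fails, and pass to a subsequence on which the corresponding quantity is bounded. We show that $L$ is harmonic on $S$.

\emph{Step 1: a factorization.} There is a constant $D$ such that, for every component $\Gamma$ of every $Y_n$, the projection factors through smooth curves as
\[
\widetilde\Gamma\longrightarrow\Gamma'\longrightarrow S,
\]
where $\widetilde\Gamma$ is the normalization, the first map has degree $e(\Gamma)\leq D$, and the second has at most $2D\deg(\Gamma'/S)$ ramification points. If the ratio of genus to degree is bounded, take $\Gamma'=\widetilde\Gamma$ and use the Riemann--Hurwitz formula. If $\Gamma$ has a rational function $\varphi$ of degree at most $D$, let $\Gamma'$ be the normalization of the image of $(t,\varphi)$ in $S\times\P^1$. The bound then follows from the adjunction formula on $\overline S\times\P^1$.

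\emph{Step 2: multivalued graphs.} Project the ramification points of all the curves $\Gamma'$ to $S$, with weight $e(\Gamma)/\deg Y_n$. We get measures of mass at most $2D$, which converge vaguely after extraction. All but finitely many points of $S$ lie in a disk $U$ whose closure has limit mass less than $1/4$.

Fix such a disk. As in Corollary~\ref{c:local}, for large $n$ the sheets of the curves $\Gamma'$ which are graphs over $U$ have total weight at least $1/2$. The preimage in $\widetilde\Gamma$ of such a sheet defines a holomorphic map $\xi:U\to\operatorname{Sym}^e(\C^2)$, with $e\leq D$ and $\xi(t)$ supported on $K_t$. These maps lie in a compact family, by Montel's theorem. Give each of them the weight $1/\deg Y_n$, and take a limit measure $\sigma$. Then $\sigma\neq0$ and, by Lemma~\ref{l:galois},
\begin{equation}\label{e:multi}
\int\xi(t)\,d\sigma(\xi)\leq\mu_t\qquad\text{for all algebraic }t\in U,
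\end{equation}
where $\xi(t)$ is viewed as a sum of $e$ Dirac masses.

\emph{Step 3: webs.} Each $\xi$ splits as a sum of graphs near every point outside a discrete subset of $U$. Call $t$ \emph{bad} if the maps which do not split near $t$ have positive $\sigma$-measure. There are only countably many bad points. Otherwise, a compact subset of $U$ would contain infinitely many for which this measure exceeds a fixed $\varepsilon>0$, and some $\xi$ would fail to split at infinitely many of them.

If $t$ is not bad, a set of maps $\xi$ of positive measure split over a common disk around $t$. Their branches define a non-zero measure on graphs, to which Lemma~\ref{l:web} applies by \eqref{e:multi}. By Theorem~\ref{t:main}(ii), $L$ is harmonic near $t$.

So the continuous function $L$ is harmonic outside a closed countable set. Hence it is harmonic on $S$, and the bifurcation locus is empty. This proves the first assertion.

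For the last assertions, suppose that $L$ is harmonic. Apply Theorem~\ref{t:main}(iii) on the universal cover of $S$. With Proposition~\ref{p:cycles}, it shows that a set of saddles of asymptotic density one persist as saddles along all paths in $S$. By \cite[\S1.4 and \S2.2]{CD26}, an irreducible algebraic family with this property is constant if it consists of monic centered H\'enon maps, or of compositions of such maps with fixed multi-Jacobian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ubc}]
By Theorem~\ref{t:gon}, only finitely many dynatomic curves have gonality at most $2D$. Let $N$ bound their periods and the sum of their degrees.

In (1), a periodic point defines a non-constant map from a curve of gonality at most $D$ to a dynatomic curve. The latter then has gonality at most $D$. Each such curve $\Gamma$ accounts for at most $\deg\Gamma$ points over $t$.

In (2), the point $(t,z)$ lies on one of the finitely many dynatomic curves of exact period $n$, and these have gonality larger than $2D$. By Frey's theorem \cite{Fre94}, such a curve has only finitely many points of degree at most $D$.
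\end{proof}

\begin{thebibliography}{BLS93b}

\bibitem[BBD18]{BBD18} F.~Berteloot, F.~Bianchi, C.~Dupont, \emph{Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P^k$}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[BD17]{BD17} P.~Berger, R.~Dujardin, \emph{On stability and hyperbolicity for polynomial automorphisms of $\C^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[BJX26]{BJX26} F.~Bianchi, Z.~Ji, J.~Xie, \emph{Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces}, arXiv:2611.06211.

\bibitem[BLS93a]{BLS93a} E.~Bedford, M.~Lyubich, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. 112 (1993).

\bibitem[BLS93b]{BLS93b} E.~Bedford, M.~Lyubich, J.~Smillie, \emph{Distribution of periodic points of polynomial diffeomorphisms of $\C^2$}, Invent. Math. 114 (1993).

\bibitem[BO18]{BO18} S.~Ben Ovadia, \emph{Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds}, J. Mod. Dyn. 13 (2018).

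\bibitem[BS91]{BS91} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991).

\bibitem[BS98]{BS98} E.~Bedford, J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. V}, J. Geom. Anal. 8 (1998).

\bibitem[Buz20]{Buz20} J.~Buzzi, \emph{The degree of Bowen factors and injective codings of diffeomorphisms}, J. Mod. Dyn. 16 (2020).

\bibitem[CD26]{CD26} S.~Cantat, R.~Dujardin, \emph{Multiplier rigidity for complex H\'enon maps}, arXiv:2603.09445.

\bibitem[DeM03]{DeM03} L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[dT10]{dT10} H.~de Th\'elin, \emph{Sur les automorphismes r\'eguliers de $\C^k$}, Publ. Mat. 54 (2010).

\bibitem[DL15]{DL15} R.~Dujardin, M.~Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015).

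\bibitem[DP20]{DP20} J.~Doyle, B.~Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. 156 (2020).

\bibitem[DS14]{DS14} T.-C.~Dinh, N.~Sibony, \emph{Rigidity of Julia sets for H\'enon type maps}, J. Mod. Dyn. 8 (2014).

\bibitem[DS16]{DS16} T.-C.~Dinh, N.~Sibony, \emph{Equidistribution of saddle periodic points for H\'enon-type automorphisms of $\C^k$}, Math. Ann. 366 (2016).

\bibitem[Duj07]{Duj07} R.~Dujardin, \emph{Continuity of Lyapunov exponents for polynomial automorphisms of $\C^2$}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[Duj21]{Duj21} R.~Dujardin, \emph{Geometric methods in holomorphic dynamics}, arXiv:2109.04185.

\bibitem[Fre94]{Fre94} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. 85 (1994).

\bibitem[Gro03]{Gro03} M.~Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003).

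\bibitem[GS01]{GS01} M.~Goldstein, W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

\bibitem[Gur70]{Gur70} B.~M.~Gurevich, \emph{Shift entropy and Markov measures in the space of paths of a countable graph}, Dokl. Akad. Nauk SSSR 192 (1970).

\bibitem[Ing14]{Ing14} P.~Ingram, \emph{Canonical heights for H\'enon maps}, Proc. Lond. Math. Soc. 108 (2014).

\bibitem[JX26]{JX26} Z.~Ji, J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[Kal11]{Kal11} B.~Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011).

\bibitem[Kat80]{Kat80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[Lee13]{Lee13} C.~G.~Lee, \emph{The equidistribution of small points for strongly regular pairs of polynomial maps}, Math. Z. 275 (2013).

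\bibitem[Lyu83]{Lyu83} M.~Lyubich, \emph{Some typical properties of the dynamics of rational maps}, Russian Math. Surveys 38 (1983).

\bibitem[MSS83]{MSS83} R.~Ma\~n\'e, P.~Sad, D.~Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).

\bibitem[Pha05]{Pha05} N.-M.~Pham, \emph{Lyapunov exponents and bifurcation current for polynomial-like maps}, arXiv:math/0512557.

\bibitem[Sib99]{Sib99} N.~Sibony, \emph{Dynamique des applications rationnelles de $\P^k$}, Panor. Synth\`eses 8 (1999).

\bibitem[SS74]{SS74} M.~Shub, D.~Sullivan, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology 13 (1974).

\end{thebibliography}

\end{document}
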